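\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\LH}{\operatorname{LH}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PT}{\mathrm P}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QMA}{\mathrm{QMA}}
\newcommand{\StoqMA}{\mathrm{StoqMA}}
\newcommand{\ket}[1]{\lvert #1\rangle}
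\newcommand{\bra}[1]{\langle #1\rvert}

\title{A Classification of Local Hamiltonian Problems\\
for Arbitrary Qubit Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of estimating the ground energy of Hamiltonians
built, with weights of either sign, from any fixed finite set of qubit
interactions. The interactions may involve any number of qubits, and no
one-qubit terms are assumed. The problem is in $\PT$ if every interaction is
1-local. Otherwise it is $\NP$-complete if the interactions are diagonal in a
common one-qubit basis, $\StoqMA$-complete if this holds only up to 1-local
terms, and $\QMA$-complete in all remaining cases. This completes the qubit
classification of Cubitt and Montanaro, which covers two-qubit interactions and
sets containing every one-qubit term. Our proof manufactures a one-qubit field
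from the given interactions. Large blocks of auxiliary sites serve as classical
reference states, and Hilbert's basis theorem shows that finitely many penalties
make their remaining degeneracy harmless. Contracting an interaction with its
adjoint then reduces the problem to two-qubit terms. The reference states exist
in every local dimension, and we use them to show that every set of qudit
interactions that is not 1-local is $\NP$-hard.
\end{abstract}

\section{Introduction}

Classical constraint satisfaction is organized by classification theorems. In
1978 Schaefer showed that each finite set of Boolean relations defines a problem
that is either in $\PT$ or $\NP$-complete~\cite{Sch78}. For optimization with
weights of both signs, Jonsson proved a Boolean dichotomy~\cite{Jon00}, and
Jonsson and Krokhin extended it to all finite domains~\cite{JK07}. The quantum
counterpart is the local Hamiltonian problem. Kitaev proved it
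$\QMA$-complete~\cite{KSV02}, and Kempe, Kitaev, and Regev showed that two-qubit
terms already suffice~\cite{KKR06}.

Cubitt and Montanaro asked in 2013 for the quantum analogue of these
classifications~\cite[Problem~3]{CM16}. Fix a finite set $\cS$ of interactions
on qubits, and allow each to be placed anywhere with a weight of either sign.

\begin{center}
\itshape
Which properties of $\cS$ determine the complexity\\
of estimating the ground energy?
\end{center}

They answered the question when every interaction involves at most two qubits,
and also when $\cS$ contains all one-qubit terms. Bravyi and Hastings identified
their intermediate class as $\StoqMA$~\cite{BH17}. The general case was left
open, with two obstacles named in~\cite{CM16}. No suitable normal form is known
for interactions on three or more qubits, and the reduction to two-qubit
interactions uses one-qubit terms that $\cS$ need not contain. Later work went
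in other directions. Piddock and Montanaro classified qudit interactions when
all one-site terms are free, and treated several two-qudit families without
them~\cite{PM21}. Two-qubit interactions with positive weights are studied
in~\cite{PM17,MS26}, and particular hard interactions with unit weights are
constructed in~\cite{Hec26}.

We answer the question for every finite set of qubit interactions. The four
complexity classes of the two-qubit theorem are the only ones that occur, and
the ranks of two matrices decide among them.

The answer depends on whether the whole set shares one basis. Each of the
interactions $X^{\otimes4}$ and $Z^{\otimes4}$ is diagonal in some one-qubit
basis, and each gives an $\NP$-complete problem. Together they give a
$\QMA$-complete problem, although the set contains no term on fewer than four
qubits.

\subsection{The classification}

An \emph{interaction} is a Hermitian operator on $(\mathbb C^d)^{\otimes k}$ for
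some $k\ge1$. We call its tensor factors \emph{slots}. The real and imaginary
parts of its entries are fixed polynomial-time computable numbers. An
\emph{$\cS$-Hamiltonian} is a sum $H=\sum_j\alpha_jh_j$, where $\alpha_j$ is
rational and $h_j$ is a member of $\cS$ placed on an ordered tuple of distinct
sites. Write $\lambda(H)$ for its least eigenvalue and $w(H)=\sum_j|\alpha_j|$
for its total weight.

An instance of $\LH(\cS)$ consists of $H$, rationals $E_0<E_1$, and a unary
integer $s$ with $w(H)\le s$ and $E_1-E_0\ge1/s$. The task is to distinguish
$\lambda(H)\le E_0$ from $\lambda(H)\ge E_1$. Up to rounding and padding, this
is the $\cS$-Hamiltonian problem of~\cite{CM16}. For $d=2$ consider three
conditions.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item \emph{1-local interactions.} Every member of $\cS$ is a sum of operators
that each act on one slot.
\item \emph{A common diagonal basis.} One orthonormal basis of $\mathbb C^2$,
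used in every slot, makes every member of $\cS$ diagonal.
\item \emph{A common diagonal basis up to fields.} One such basis makes every
member of $\cS$ the sum of a diagonal operator and a 1-local operator.
\end{enumerate}

\begin{theorem}[Qubit classification]
\label{thm:main}
Let $\cS$ be a finite set of qubit interactions. If \textup{(i)} holds, then
$\LH(\cS)\in\PT$. Otherwise, if \textup{(ii)} holds, $\LH(\cS)$ is
$\NP$-complete. Otherwise, if \textup{(iii)} holds, it is $\StoqMA$-complete.
If all three conditions fail, it is $\QMA$-complete.
\end{theorem}

All classes are classes of promise problems, and hardness is under
deterministic polynomial-time many-one reductions. Condition (i) makes sense
for every $d$, and it marks the boundary of tractability there too.

\begin{theorem}[Dichotomy in every dimension]
\label{thm:qudit}
Let $\cS$ be a finite set of interactions of any local dimension $d\ge2$. If
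every member is 1-local, then $\LH(\cS)\in\PT$. Otherwise $\LH(\cS)$ is
$\NP$-hard.
\end{theorem}

Theorem~\ref{thm:qudit} extends the dichotomy of~\cite{JK07} from diagonal
interactions to arbitrary ones. For $d\ge3$ we do not determine which of the
hard sets are complete for $\NP$, $\StoqMA$, or $\QMA$. Our reductions preserve
the ground energy. We make no claim about spectral gaps or geometric locality.

\subsection{Structural consequences of the classification}
\label{sec:consequences}

For a qubit interaction $h$, a slot $i$, and a Hermitian operator $O$ on the
other slots, the \emph{slice} $\Tr_{\ne i}\bigl(h\,(I_i\otimes O)\bigr)$ is a
one-qubit operator. The Bloch vector of a one-qubit operator $A$ is
$(\Tr AX,\Tr AY,\Tr AZ)$. Let $F(\cS)\subseteq\R^3$ be the span of the Bloch
vectors of all slices of members of $\cS$. Let $W(\cS)\subseteq F(\cS)$ be the
span obtained from traceless $O$ alone.

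Take $O$ to be a Pauli string. Then $F(\cS)$ lies on the $z$-axis exactly when
every string in the Pauli expansions of the members of $\cS$ uses only $I$ and
$Z$. Likewise $W(\cS)$ lies on that axis exactly when this holds for the strings
of weight at least two, and $W(\cS)=0$ exactly when there are no such strings.
A common change of basis rotates both spaces. Therefore
\begin{equation}
\label{eq:ranks}
\text{(i)}\iff W(\cS)=0,\qquad
\text{(ii)}\iff\dim F(\cS)\le1,\qquad
\text{(iii)}\iff\dim W(\cS)\le1.
\end{equation}

\begin{corollary}[Two interactions determine the class]
Every finite set of qubit interactions has a subset of size at most two in the
same case of Theorem~\ref{thm:main}.
\end{corollary}
\begin{proof}
Both spaces are sums of the spaces of the individual interactions. If
$\dim W\ge2$, choose interactions supplying two independent vectors of $W$. If
$\dim W=1$, choose an interaction supplying $W$, and add one supplying a vector
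of $F\setminus W$ if there is such a vector. If $W=0$, any subset will do.
\end{proof}

The sets $\{X\otimes X,Z\otimes Z\}$ and $\{Z\otimes Z,X\}$ show that two
interactions can be necessary. Table~\ref{tab:examples} lists examples on three
and four qubits.

\begin{table}[htb]
\centering\small
\caption{Ground-energy problems with signed weights and unrestricted placements.}
\label{tab:examples}
\begin{tabular}{llcl}
\toprule
Interaction set & Model & $(\dim W,\dim F)$ & Complete for\\
\midrule
$\{Z\otimes Z\otimes Z\}$ & Three-spin Ising & $(1,1)$ & $\NP$\\
$\{Z\otimes Z\otimes Z+X\otimes I\otimes I\}$ & Ising with a tied field & $(1,2)$ & $\StoqMA$\\
$\{Z\otimes X\otimes Z\}$ & Cluster term & $(2,2)$ & $\QMA$\\
$\{X^{\otimes4},Z^{\otimes4}\}$ & Toric-code terms & $(2,2)$ & $\QMA$\\
$\{\sum\epsilon_{\mu\nu\kappa}\,\sigma_\mu\otimes\sigma_\nu\otimes\sigma_\kappa\}$
 & Spin chirality & $(3,3)$ & $\QMA$\\
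\bottomrule
\end{tabular}
\end{table}

\subsection{Techniques}

Our reduction to two qubits parallels a step in Liu and Meng's dichotomy for exact circuit
amplitudes~\cite{LM26}. Their gate libraries need not contain one-qubit gates,
so they manufacture the missing resources from the library itself. They pin
ports to basis states and contract a tensor with its adjoint to obtain
two-port objects. They then prove that any number of copies can be used jointly
at polynomial cost, and apply an existing classification. Contraction with the
adjoint is known as mating in the Holant literature, for example
in~\cite{GST26}. We follow~\cite{LM26} in choosing auxiliary constants by
real closed field transfer.

Two features of circuits are missing here. A circuit has basis states at its
boundary, whereas an auxiliary site of a Hamiltonian takes whichever state
lowers the energy. Also, their interpolation needs exact answers, whereas a
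ground energy is known only approximately.

\paragraph{Obtaining pins from a reference.}
If a slot is averaged over a large block of auxiliary sites, it behaves as
though contracted with a classical density matrix. This is a de Finetti
phenomenon~\cite{KR05,BH16}, and the block plays the role of a quantum reference
frame~\cite{KMP04,BRS07}. The difficulty is to control its state. A penalty may
have a continuum of minimizers that are not related by any symmetry of $\cS$.

We use the Hamiltonians to be simulated as further penalties. If one of them
distinguishes two minimizers, we add it and shrink the set. The new set is cut
out of the old one by a single determinant, so Hilbert's basis theorem stops the
process. From then on every instance has the same ground energy at every
remaining minimizer. This termination argument is the main new step. Its
classical counterpart is the addition of constants to a core~\cite{BJK05}, where
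the domain is finite and termination is immediate.

\paragraph{Contracting an interaction with its adjoint.}
For qubits, one nonscalar field pins auxiliary sites to either of two basis
states. Two copies of an interaction that share pinned sites act through a
second-order mediator gadget~\cite{KKR06,OT08}. The result is a contraction of
the interaction with its adjoint. Its correlation matrix is positive
semidefinite, so no direction is lost by cancellation. Summing over all pinned
strings makes the unwanted one-qubit terms scalar. The two-qubit theorem
of~\cite{CM16} then applies, and no normal form is needed.

\paragraph{Arbitrary local dimension.}
We adjoin as many fields as possible. The reference states then give a bilinear
optimization problem over a convex body, with every linear term available. We
prove that all such problems are $\NP$-hard. For product states of two-qubit
interactions, a related hardness theorem is due to Kallaugher, Parekh, Thompson,
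Wang, and Yirka~\cite{KPT25}.

\subsection{Organization of the paper}
Section~\ref{sec:reference} constructs the reference states.
Section~\ref{sec:qubits} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:qudits} proves Theorem~\ref{thm:qudit}.
Appendix~\ref{app:conventions} fixes the arithmetic conventions,
Appendix~\ref{app:estimates} proves three energy estimates, and
Appendix~\ref{app:bilinear} treats the bilinear problem.

\section{From fixed interactions to reference states}
\label{sec:reference}

In this section $d$ is arbitrary. Let $\K$ be the field of real numbers
algebraic over the real and imaginary parts of the entries of $\cS$. All
auxiliary interactions have entries in $\K(i)$.

Write $\cT\preceq\cS$ if the following task can be done in time polynomial in
the length of $J$, in $w(J)$, and in $1/\varepsilon$. Given a $\cT$-Hamiltonian
$J$ and $\varepsilon>0$, output an $\cS$-Hamiltonian $H$ of polynomial total
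weight and a rational $c$ with
\[
 |\lambda(H)-c-\lambda(J)|\le\varepsilon .
\]
This relation is transitive, and it gives a many-one reduction from $\LH(\cT)$
to $\LH(\cS)$. We may adjoin any fixed $\K$-linear combination of placed
interactions and the identity, by expanding it and rounding the weights.

\subsection{Labelled Hamiltonians and the reference theorem}

Let $\cD$ be the set of $d\times d$ density matrices. Put
$h(A_1,\ldots,A_k)=\Tr\bigl(h\,(A_1\otimes\cdots\otimes A_k)\bigr)$. A dot marks
a slot left uncontracted, so $h(\cdot,A_2,\ldots,A_k)$ is a one-site operator.

Fix $m$ \emph{labels} $1,\ldots,m$. A \emph{labelled Hamiltonian} $G$ is defined
like an $\cS$-Hamiltonian, except that a slot may hold a label in place of a
site. The sites and labels within one term are distinct. For
$\omega\in\cD^m$, let $G(\omega)$ be the operator on the sites obtained by
contracting each slot labelled $a$ with $\omega_a$. The function
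$\lambda_G(\omega)=\lambda(G(\omega))$ is semialgebraic over $\K$. It is
Lipschitz with constant $O(w(G))$, because $G(\omega)$ is Lipschitz in operator
norm. An \emph{objective} is a labelled Hamiltonian with no sites, and so is a
real polynomial in $\omega$.

Let $\cS[\omega]\supseteq\cS$ be the finite set obtained by contracting any
proper subset of the slots of a member of $\cS$ with states $\omega_a$ having
distinct labels.

\begin{theorem}[Reference states]
\label{thm:reference}
Every objective $g$ has a minimizer $\omega^*\in\cD^m$, with entries in $\K(i)$,
such that $\cS[\omega^*]\preceq\cS$.
\end{theorem}

An arbitrary minimizer is not claimed to work. For example, let
$\cS=\{X\otimes X+Z\otimes Z,\ Z^{\otimes3}\}$. The minimizers of an objective
built from the first interaction can be rotated in the $xz$-plane, but such a
rotation changes the contractions of the second. The next subsection removes
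this ambiguity.

\subsection{Making the minimizers indistinguishable}

Given continuous functions $f_1,\ldots,f_q$ on a nonempty compact set
$\Omega_0$, define their \emph{successive minima} by
\begin{equation}
\label{eq:successive}
 c_j=\min_{\Omega_{j-1}}f_j,\qquad
 \Omega_j=\{z\in\Omega_{j-1}:f_j(z)=c_j\}.
\end{equation}

\begin{lemma}[Stabilization]
\label{lem:stable}
There are labelled Hamiltonians $G_1=g,G_2,\ldots,G_q$ with the following
property. For $\Omega_0=\cD^m$ and $f_j=\lambda_{G_j}$, the function
$\lambda_G$ is constant on $\Omega_q$ for every labelled Hamiltonian $G$.
\end{lemma}
\begin{proof}
Start with $G_1=g$. Whenever some $\lambda_G$ is nonconstant on $\Omega_j$, put
$G_{j+1}=G$. Then $\Omega_{j+1}$ is a nonempty proper subset of $\Omega_j$.

Consider $p_j(\omega)=\det\bigl(G_j(\omega)-c_jI\bigr)$, a real polynomial in
the real coordinates of $\omega$. For $\omega\in\Omega_{j-1}$, every eigenvalue
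of $G_j(\omega)$ is at least $c_j$. Hence $p_j(\omega)=0$ exactly when the least
eigenvalue equals $c_j$. By induction,
\[
 \Omega_j=\{\omega\in\cD^m:p_1(\omega)=\cdots=p_j(\omega)=0\}.
\]
Since $\Omega_{j+1}\ne\Omega_j$, the polynomial $p_{j+1}$ lies outside the ideal
$(p_1,\ldots,p_j)$. The number of variables is fixed, even though the $G_j$ may
have ever more sites. By Hilbert's basis theorem this ascending chain of ideals
is finite, so the process stops.
\end{proof}

\subsection{Evaluating a Hamiltonian with the reference}

Two estimates turn Lemma~\ref{lem:stable} into a reduction. Both are proved in
Appendix~\ref{app:estimates}. The first enforces successive minima with
polynomial weights.

\begin{lemma}[Penalties]
\label{lem:penalty}
Let $f_1,\ldots,f_q$ be fixed Lipschitz semialgebraic functions on a nonempty
compact semialgebraic set $\Omega_0$, with successive minima
as in~\eqref{eq:successive}. For each integer $R\ge2$ one can compute, in time
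$R^{O(1)}$, positive integers $M_j\le R^{O(1)}$ with the following property. Put
$P=\sum_jM_j(f_j-c_j)$. If $\Phi:\Omega_0^n\to\R$ is $R$-Lipschitz in each
argument, then
\[
 \min_{\Omega_q^n}\Phi-\frac nR
 \ \le\ \min_{z\in\Omega_0^n}\Bigl(\Phi(z)+\sum_{u=1}^nP(z_u)\Bigr)
 \ \le\ \min_{\Omega_q^n}\Phi .
\]
\end{lemma}

The second estimate removes the labels. Give each label its own block of $2N$
new sites. In each term of $G$, average over all ways of replacing its labels by
sites of their blocks. The result $G^{(N)}$ is an $\cS$-Hamiltonian with the
same total weight. If the interactions have at most $k$ slots, each term gives
at most $(2N)^k$ new terms.

\begin{lemma}[Mean-field blocks]
\label{lem:meanfield}
There is a constant $C_{\cS}$, independent of the numbers of sites and labels,
such that
\[
 \min_{\cD^m}\lambda_G-C_{\cS}\,w(G)/\sqrt N
 \ \le\ \lambda(G^{(N)})\ \le\ \min_{\cD^m}\lambda_G .
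\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:reference}]
Fix $G_1,\ldots,G_q$ from Lemma~\ref{lem:stable}. Inductively, each $c_j$ lies
in $\K$ and each $\Omega_j$ is semialgebraic over $\K$. Choose
$\omega^*\in\Omega_q$ with coordinates in $\K$. It minimizes $g$ because
$\Omega_q\subseteq\Omega_1$. These data depend only on $\cS$ and $g$.

An $\cS[\omega^*]$-Hamiltonian $J$ equals $G(\omega^*)$ for a labelled
Hamiltonian $G$ with the same weights. By Lemma~\ref{lem:stable},
$\lambda_G=\lambda(J)$ everywhere on $\Omega_q$. Choose an integer
$R=O(1+w(J)+1/\varepsilon)$ that exceeds $2$, $3/\varepsilon$, and the Lipschitz
constant of $\lambda_G$. Take the weights $M_j$ of Lemma~\ref{lem:penalty} and
form
\[
 G'=G+\sum_{j=1}^qM_jG_j ,
\]
where the $q+1$ summands have disjoint sets of sites and share the labels.
Ground energies add over disjoint sites, so
$\lambda_{G'}=\lambda_G+\sum_jM_j\lambda_{G_j}$. Lemma~\ref{lem:penalty} with
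$n=1$ gives
\[
 \Bigl|\min_{\cD^m}\lambda_{G'}-\sum_jM_jc_j-\lambda(J)\Bigr|\le\varepsilon/3 .
\]
Output $H=G'^{(N)}$ with $N=\lceil(3C_{\cS}w(G')/\varepsilon)^2\rceil$, and a
rational $c$ within $\varepsilon/3$ of $\sum_jM_jc_j$.
Lemma~\ref{lem:meanfield} bounds the total error by $\varepsilon$. All sizes and
weights are polynomial.
\end{proof}

\begin{corollary}[A field is free]
\label{cor:field}
If $\cS$ contains a nonscalar interaction, there is a nonscalar one-site
operator $L$ with $\cS\cup\{L\}\preceq\cS$.
\end{corollary}
\begin{proof}
Choose $h\in\cS$ and order its $k$ slots so that it acts nontrivially on the
first. Consider the objective
\[
 g(\omega)=h(\omega_1,\omega_3,\ldots,\omega_{k+1})
          -h(\omega_2,\omega_3,\ldots,\omega_{k+1}).
\]
Density matrices span all Hermitian matrices, and their differences span the
traceless ones. Hence $g$ is not identically zero. Exchanging $\omega_1$ and
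$\omega_2$ reverses its sign, so its minimum is negative. At the minimizer from
Theorem~\ref{thm:reference}, the operator
$L=h(\cdot,\omega^*_3,\ldots,\omega^*_{k+1})$ satisfies
$\Tr L\omega_1^*<\Tr L\omega_2^*$. It is therefore nonscalar.
\end{proof}

\section{Classification of the qubit interaction sets}
\label{sec:qubits}

Now let $d=2$. We reduce to the following known case.

\begin{theorem}[{Cubitt--Montanaro~\cite[Theorem~7]{CM16}, with
Bravyi--Hastings~\cite{BH17}}]
\label{thm:cm}
The conclusion of Theorem~\ref{thm:main} holds when every member of $\cS$ acts
on at most two qubits.
\end{theorem}

By~\eqref{eq:ranks}, it is enough to produce two-qubit interactions without
lowering either rank.

\begin{theorem}[Reduction to two qubits]
\label{thm:two}
For every finite set $\cS$ of qubit interactions there is a finite set
$\cT\preceq\cS$ of interactions on at most two qubits with
$\dim W(\cT)\ge\dim W(\cS)$ and $\dim F(\cT)\ge\dim F(\cS)$.
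\end{theorem}

We use the standard second-order estimate (compare~\cite{BH17}). A short proof
of this form is in Appendix~\ref{app:estimates}.

\begin{lemma}[Perturbation]
\label{lem:perturb}
Let $H_0$ be positive semidefinite with all nonzero eigenvalues at least one,
and let $P$ be the projector onto its kernel, with $P\ne0$. Let $U,V$ be
Hermitian, of norm at most $\Lambda\ge1$, with $PVP=0$. Let $E$ be the least
eigenvalue of $P(U-VH_0^{-1}V)P$ on the range of $P$, where $H_0$ is inverted on
the range of $I-P$. For $0<\theta\le1/(6\Lambda)$,
\[
 \bigl|\lambda(\theta^{-2}H_0+\theta^{-1}V+U)-E\bigr|=O(\theta\Lambda^3).
\]
\end{lemma}

\subsection{Pinning slots to basis states}

If all members of $\cS$ are scalar, Theorem~\ref{thm:two} is trivial. Otherwise
take $L$ from Corollary~\ref{cor:field} and pass to its eigenbasis in every
slot. This preserves all spectra and both ranks. Each basis projector is a
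combination of $L$ and $I$, so
\[
 \cS_1=\cS\cup\{\ket0\bra0,\ket1\bra1\}\preceq\cS .
\]

Let $\cS_2\supseteq\cS_1$ consist of all operators obtained by contracting a
proper subset of the slots of a member of $\cS_1$ with basis projectors. To
simulate an $\cS_2$-Hamiltonian, give each contracted slot of each term a
private auxiliary qubit. Let $U$ be the resulting sum of uncontracted terms. Let
$H_0$ be the sum, over the auxiliary qubits, of the projector onto the unwanted
basis state. Lemma~\ref{lem:perturb} with $V=0$ gives $\cS_2\preceq\cS_1$.

\subsection{Contracting an interaction with its adjoint}

Fix $h\in\cS$ with $k\ge2$ slots, and one slot $i$. Put
\[
 h^\circ=h-I_i\otimes\tfrac12\Tr_ih .
\]
The partial trace is the sum of the two basis contractions of slot $i$, so
$h^\circ$ is a linear combination of placed members of $\cS_2$. For strings
$x,y\in\{0,1\}^{k-1}$ on the other slots, define the one-qubit operator
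\[
 M_{yx}=\bra yh^\circ\ket x=A_{yx}+iB_{yx},
\]
with $A_{yx}$ and $B_{yx}$ Hermitian. These operators are traceless, and
$M_{xy}=M_{yx}^\dagger$. Also $M_{xx}$ differs by a scalar from
$\bra xh\ket x\in\cS_2$. With $|x\oplus y|$ the Hamming distance, set
\begin{equation}
\label{eq:K}
 K_{h,i}=\sum_{x\ne y}
 \frac{M_{yx}^\dagger\otimes M_{yx}+M_{yx}\otimes M_{yx}^\dagger}{|x\oplus y|}
 =2\sum_{x\ne y}
 \frac{A_{yx}\otimes A_{yx}+B_{yx}\otimes B_{yx}}{|x\oplus y|},
\end{equation}
where the sums run over ordered pairs. Let $\cT$ consist of all the $K_{h,i}$
and all members of $\cS_2$ on at most two qubits.

\begin{lemma}
\label{lem:mating}
$\cT\preceq\cS_2$.
\end{lemma}
\begin{proof}
Consider a term $\alpha K_{h,i}$ on sites $u,v$, and put
$\eta=-\operatorname{sign}\alpha$. For every $x\in\{0,1\}^{k-1}$ introduce a
private register $r_x$ of $k-1$ qubits. Its contribution to $H_0$ is the Hamming
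distance from $x$, which is a sum of basis projectors. Its contribution to $V$
is
\[
 V_x=\sqrt{|\alpha|}\,
 \Bigl[\bigl(h^\circ_{u,r_x}-(M_{xx})_u\bigr)
   +\eta\bigl(h^\circ_{v,r_x}-(M_{xx})_v\bigr)\Bigr],
\]
where slot $i$ is placed on $u$ or $v$ and the other slots on $r_x$. Do this for
every such term, and let $U$ be the sum of the remaining terms.

Acting on the register state $\ket x$, we have
\[
 V_x\ket x=\sqrt{|\alpha|}\sum_{y\ne x}N_{yx}\otimes\ket y,
 \qquad N_{yx}=(M_{yx})_u+\eta\,(M_{yx})_v .
\]
Thus $PVP=0$. Each $V_xP$ excites its own register and no other, so distinct
registers give no cross terms in $PVH_0^{-1}VP$. The registers of the chosen
term contribute
\[
 -|\alpha|\sum_{x\ne y}\frac{N_{yx}^\dagger N_{yx}}{|x\oplus y|}
 =\alpha K_{h,i}-|\alpha|(D_u+D_v),
 \qquad D=\sum_{x\ne y}\frac{M_{yx}^\dagger M_{yx}}{|x\oplus y|},
\]
to $-PVH_0^{-1}VP$. Pairing $(x,y)$ with $(y,x)$ shows that
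\[
 D=\sum_{x\ne y}\frac{A_{yx}^2+B_{yx}^2}{|x\oplus y|}.
\]
The square of a traceless Hermitian $2\times2$ matrix is scalar. Hence $D$ is a
fixed scalar, and the effective Hamiltonian is the target plus a known constant.
The norms of $U$ and $V$ are polynomial, so Lemma~\ref{lem:perturb} applies with
inverse-polynomial $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We have $\cT\preceq\cS_2\preceq\cS_1\preceq\cS$. It remains to show, in the
eigenbasis of $L$, that $W(\cS)\subseteq W(\cT)$ and $F(\cS)\subseteq F(\cT)$.
One-qubit members of $\cS$ belong to $\cT$, so fix $h$ and $i$ as above. The
traceless Hermitian operators $O$ on the other slots are spanned by two
families.

The first consists of $\ket x\bra y+\ket y\bra x$ and
$i(\ket x\bra y-\ket y\bra x)$ for $x\ne y$. Up to adding scalars, their slices
are $2A_{yx}$ and $-2B_{yx}$. Let $a_{yx},b_{yx}$ be the Bloch vectors of
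$A_{yx},B_{yx}$. By~\eqref{eq:K}, the correlation matrix of $K_{h,i}$ is
\[
 \bigl(\Tr K_{h,i}(\sigma_\mu\otimes\sigma_\nu)\bigr)_{\mu,\nu}
 =2\sum_{x\ne y}\frac{a_{yx}a_{yx}^T+b_{yx}b_{yx}^T}{|x\oplus y|}.
\]
Its columns belong to $W(\cT)$. The summands are positive semidefinite, so its
range contains every $a_{yx}$ and $b_{yx}$.

The second family consists of $\ket x\bra x-\ket{x'}\bra{x'}$, where $x$ and
$x'$ differ in a single slot $j$. Contract all slots except $i$ and $j$ with the
bits of $x$. This gives a member of $\cT$ whose slice at $O=\pm Z$ is the slice
in question. Thus $W(\cS)\subseteq W(\cT)$.

Finally, all Hermitian $O$ are spanned by the traceless ones and one projector
$\ket x\bra x$. The slice at this projector is $\bra xh\ket x\in\cT$. Hence
$F(\cS)\subseteq F(\cT)$.
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
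We begin with the upper bounds. Under (i), the ground energy is a sum of least
eigenvalues of one-site matrices. Under (ii), a basis string is a classical
witness. Under (iii), every instance has the form
$H_{\rm diag}+\sum_u(\beta_uX_u+\gamma_uY_u)$ in the common basis. Rotating each
qubit about the $z$-axis gives
\[
 H_{\rm diag}-\sum_u\sqrt{\beta_u^2+\gamma_u^2}\;X_u .
\]
This local Hamiltonian has nonpositive off-diagonal entries, and the
ground-energy problem for such Hamiltonians is in $\StoqMA$~\cite{BBT06}. In all
cases $\LH(\cS)\in\QMA$~\cite{KSV02}.

For hardness, take $\cT$ from Theorem~\ref{thm:two}. By~\eqref{eq:ranks}, each
of the three conditions that fails for $\cS$ also fails for $\cT$. Recall that
$\NP\subseteq\StoqMA\subseteq\QMA$. By Theorem~\ref{thm:cm}, $\LH(\cT)$ is
$\NP$-hard if (i) fails, $\StoqMA$-hard if (i) and (ii) fail, and $\QMA$-hard if
all three fail. Since $\cT\preceq\cS$, the same holds for $\LH(\cS)$.
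\end{proof}

\section{Arbitrary local dimension}
\label{sec:qudits}

For $d\ge3$ a single field need not pin a basis. We instead adjoin a maximal
space of fields and reduce from a classical problem, whose hardness is proved in
Appendix~\ref{app:bilinear}.

\begin{proposition}[Bilinear optimization over a convex body]
\label{prop:bilinear}
Fix a compact convex semialgebraic set $C\subset\R^p$ with nonempty interior and
a nonzero $p\times p$ matrix $B$, both defined over $\K$. It is $\NP$-hard to
approximate
\begin{equation}
\label{eq:bilinear}
 \min_{x_1,\ldots,x_n\in C}\ \sum_{u\ne v}w_{uv}\,x_u^TBx_v+\sum_u\ell_u\cdot x_u
\end{equation}
to inverse-polynomial additive error, for polynomially bounded rational
coefficients.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:qudit}]
The 1-local case is in $\PT$ as before. Suppose $h\in\cS$ is not 1-local, and
expand it in a product basis formed from $I$ and traceless matrices. Some term
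has traceless factors in two slots, say the first two. Then
\[
 g(\omega)=h(\omega_1-\omega_2,\ \omega_3-\omega_4,\ \omega_5,\ldots,\omega_{k+2})
\]
is a nonzero objective, and it changes sign when $\omega_1$ and $\omega_2$ are
exchanged. Theorem~\ref{thm:reference} gives a two-site interaction
$b=h(\cdot,\cdot,\omega^*_5,\ldots,\omega^*_{k+2})$ with $\{b\}\preceq\cS$ and
\begin{equation}
\label{eq:nonlocal}
 \min_{\omega\in\cD^4}\,b(\omega_1-\omega_2,\omega_3-\omega_4)<0 .
\end{equation}

Consider finite sets $\cB\ni I$ of one-site interactions, with entries in
$\K(i)$, such that $\{b\}\cup\cB\preceq\cS$. Choose one whose real span $\cM$
has the largest possible dimension, and put
\[
 \Pi=\{\sigma\in\cD:\ b(\cdot,\sigma)\in\cM\text{ and }b(\sigma,\cdot)\in\cM\}.
\]
This set is compact, convex, and semialgebraic over $\K$.

Every objective over $\{b\}\cup\cB$ has a minimizer with all its states in
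$\Pi$. Indeed, Theorem~\ref{thm:reference} gives a minimizer $\omega^*$ for
which all the fields $b(\cdot,\omega_a^*)$ and $b(\omega_a^*,\cdot)$ can be
adjoined to $\cB$. By maximality they already lie in $\cM$. Thus the minimum
over $\Pi^m$ equals the minimum over $\cD^m$. By Lemma~\ref{lem:meanfield} and
$\{b\}\cup\cB\preceq\cS$, approximating it reduces to $\LH(\cS)$, with the
objective and $m$ as part of the input.

Let $\pi(\sigma)=(\Tr M\sigma)_{M\in\cB}$. For $\sigma,\tau$ in the affine hull
of $\Pi$, both $b(\cdot,\tau)$ and $b(\sigma,\cdot)$ lie in $\cM$. Hence
$b(\sigma,\tau)$ depends only on $\pi(\sigma)$ and $\pi(\tau)$, and is affine in
each. Choose affine coordinates over $\K$ on the affine hull of $\pi(\Pi)$. In
them $C=\pi(\Pi)$ has nonempty interior, and
\[
 b(\sigma,\tau)=x^TBy+(\text{affine in }x)+(\text{affine in }y),
\]
where $x,y$ are the coordinates of $\pi(\sigma),\pi(\tau)$. The
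minimum~\eqref{eq:nonlocal} is attained in $\Pi^4$, so $B\ne0$. Every affine
function on $C$ comes from a member of $\cM$. After rounding, each
instance of~\eqref{eq:bilinear} is therefore the restriction to $\Pi^n$ of an
objective over $\{b\}\cup\cB$. Proposition~\ref{prop:bilinear} completes the
proof.
\end{proof}

\section*{AI methodology statement}
This paper was written by an AI model. Its proofs have not been refereed or
formally verified.

\appendix

\section{Arithmetic and semialgebraic conventions}
\label{app:conventions}

The field $\K$ is real closed, and each of its elements is polynomial-time
computable. To see the latter, note that such an element is a simple root of a
fixed polynomial with polynomial-time computable coefficients. On a small
rational interval around the root the derivative is bounded away from zero, so
bisection with approximate evaluations finds the root to any required precision.

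Each reduction contains finitely many constants from $\K$, fixed once $\cS$ is
fixed. Its running-time exponent may depend on $\cS$. Weights and energy shifts
computed from these constants, or by taking square roots, are rounded to
rationals. Changing the weights by a total of $\delta$ changes a ground energy,
or the minimum~\eqref{eq:bilinear}, by $O(\delta)$.

We use three facts from real algebraic geometry~\cite{BCR98}.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item A subset of $\R^p$ defined by a first-order formula over $\K$ is
semialgebraic over $\K$. If it is nonempty, it contains a point of $\K^p$.
\item Let $f,\delta$ be continuous semialgebraic functions on a compact
semialgebraic set, with $\delta=0$ wherever $f=0$. Then $|\delta|^e\le\kappa|f|$
for some positive integers $e,\kappa$. This is the \L ojasiewicz
inequality~\cite[Corollary~2.6.7]{BCR98}.
\item A semialgebraic function on $\R^p$ is three times continuously
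differentiable on a dense open semialgebraic set. Every semialgebraic set has
finitely many connected components.
\end{enumerate}

\section{Energy estimates}
\label{app:estimates}

\subsection{Successive penalties}

\begin{proof}[Proof of Lemma~\ref{lem:penalty}]
Put $\delta_j=\dist(\cdot,\Omega_j)$. By induction on $q$ we find polynomial
weights with
\begin{equation}
\label{eq:penalty}
 \sum_{j=1}^qM_j(f_j-c_j)\ \ge\ R\,\delta_q-1/R\qquad\text{on }\Omega_0 .
\end{equation}
For $q=0$ this holds because $\delta_0=0$. Let $q\ge1$. On $\Omega_{q-1}$ the
function $f_q-c_q$ is nonnegative with zero set $\Omega_q$. There
$\delta_q^e\le\kappa(f_q-c_q)$ for fixed positive integers $e,\kappa$. For
$\delta\ge0$ and $\zeta>0$ we have $\delta\le\zeta+\delta^e/\zeta^{e-1}$. Taking
$\zeta=1/(2R^2)$ and $M_q=\kappa R(2R^2)^{e-1}$ gives
\[
 M_q(f_q-c_q)-R\,\delta_q\ge-\frac1{2R}\qquad\text{on }\Omega_{q-1}.
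\]
The left side is $R'$-Lipschitz on $\Omega_0$ for an integer $R'\ge2R$ that is
polynomial in $R$. It is therefore at least $-1/(2R)-R'\delta_{q-1}$ on all of
$\Omega_0$. Adding the induction hypothesis with parameter $R'$
proves~\eqref{eq:penalty}.

The upper bound in the lemma holds because $P=0$ on $\Omega_q$. For the lower
bound, move each $z_u$ to a nearest point of $\Omega_q$. This increases $\Phi$
by at most $R\sum_u\delta_q(z_u)$, which is at most $\sum_uP(z_u)+n/R$
by~\eqref{eq:penalty}.
\end{proof}

\subsection{Mean-field blocks}

The proof conditions on a measurement of some of the sites, as
in~\cite{KR05,BH16}.

\begin{proof}[Proof of Lemma~\ref{lem:meanfield}]
For the upper bound, put every site of block $a$ in the state $\omega_a$, and
put the original sites in a ground state of $G(\omega)$.

For the lower bound, average a ground state of $G^{(N)}$ over all permutations
within each block. The resulting state $\rho$ still has energy
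$\lambda(G^{(N)})$. By symmetry, its energy is unchanged if each label is
averaged over only the last $N$ sites of its block. Fix a measurement $\{E_o\}$
whose elements span the Hermitian $d\times d$ matrices, and apply it to the first
$N$ sites of every block. Let $z$ be the list of outcomes, and let
$\langle\cdot\rangle_z$ denote expectation in the conditional state of the
unmeasured sites.

Let $A$ belong to a fixed basis of Hermitian matrices, and write
$A=\sum_o\chi(o)E_o$ with real $\chi(o)$. In one block, let $\widehat A$ be the
mean of the $N$ observed values $\chi(o)$. Let $\overline A$ be the average of
$A$ over the $N$ unmeasured sites. The number $\gamma=\Tr\rho A_uA_v$ is the same
for all distinct sites $u,v$ of the block. Expanding the averages gives
\[
 \E\widehat A^2=\gamma+O(1/N),\qquad
 \E\bigl[\widehat A\,\langle\overline A\rangle_z\bigr]=\gamma,\qquad
 \E\langle\overline A^2\rangle_z=\gamma+O(1/N).
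\]
Consequently
\[
 \E\Var_z(\overline A)\le\E\langle(\overline A-\widehat A)^2\rangle_z=O(1/N).
\]
For any operator $O$ on unmeasured sites outside this block, the
Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:factor}
 \bigl|\langle O\overline A\rangle_z
   -\langle O\rangle_z\langle\overline A\rangle_z\bigr|
 \le\|O\|\Var_z(\overline A)^{1/2}.
\end{equation}

Let $\omega_a(z)\in\cD$ be the average conditional marginal of the unmeasured
sites of block $a$, so that $\langle\overline A\rangle_z=\Tr A\omega_a(z)$ there.
Expand each interaction in products of the basis matrices. The labels within a
term are distinct, so we can apply~\eqref{eq:factor} to them one at a time. Each
term of weight $\alpha$ incurs expected error $O(|\alpha|/\sqrt N)$. Therefore
\[
 \lambda(G^{(N)})\ge\E\langle G(\omega(z))\rangle_z-O\bigl(w(G)/\sqrt N\bigr).
\]
For every $z$ we have $\langle G(\omega(z))\rangle_z\ge\min_{\cD^m}\lambda_G$,
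which proves the lemma.
\end{proof}

\subsection{Second-order perturbation}

\begin{proof}[Proof of Lemma~\ref{lem:perturb}]
Write $H=\theta^{-2}H_0+\theta^{-1}V+U$ and note that $|E|\le2\Lambda^2$. Let
$\psi$ be a unit ground vector of the effective Hamiltonian, and put
$\phi=H_0^{-1}V\psi$. The vector $\psi-\theta\phi$ has squared norm
$1+O(\theta^2\Lambda^2)$, and the quadratic form of $H$ takes the value
$E+O(\theta\Lambda^3)$ on it. This gives the upper bound.

For the lower bound, write any unit vector as $\psi+\chi$, with $P\psi=\psi$ and
$P\chi=0$. We have
\begin{gather*}
 \theta^{-1}|\bra\chi V\ket\chi|\le\Lambda\theta^{-1}\|\chi\|^2,\qquad
 2|\bra\chi U\ket\psi|\le\theta\Lambda+\Lambda\theta^{-1}\|\chi\|^2,\\
 |\bra\chi(U-E)\ket\chi|\le3\Lambda^2\|\chi\|^2\le\Lambda\theta^{-1}\|\chi\|^2 .
\end{gather*}
Since $\|\chi\|^2\le\bra\chi H_0\ket\chi$, the expectation of $H-E$ is at least
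\[
 \theta^{-2}(1-3\theta\Lambda)\bra\chi H_0\ket\chi
 +2\theta^{-1}\operatorname{Re}\bra\chi V\ket\psi
 +\bra\psi(U-E)\ket\psi-\theta\Lambda .
\]
Complete the square in $\chi$ and use
$(1-3\theta\Lambda)^{-1}\le1+6\theta\Lambda$. The result is at least
\[
 \bra\psi(U-VH_0^{-1}V-E)\ket\psi-6\theta\Lambda^3-\theta\Lambda
 \ \ge\ -7\theta\Lambda^3 .\qedhere
\]
\end{proof}

\section{Bilinear optimization over a convex body}
\label{app:bilinear}

We prove Proposition~\ref{prop:bilinear} by reduction from Max-Cut~\cite{GJS76}.
Let $\Gamma$ be a graph with $n$ vertices and maximum cut size
$\operatorname{mc}(\Gamma)$. In each of two cases we assign a block of variables
to every vertex and restrict it by successive minima. A coupling term $\Phi$
then has minimum $-\beta\operatorname{mc}(\Gamma)$ over the restricted blocks,
for a fixed $\beta>0$. Since $\Phi$ is $O(n)$-Lipschitz in each block,
Lemma~\ref{lem:penalty} enforces the restrictions with polynomial weights and
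error at most $\beta/10$.

\subsection{Polytopes}

Suppose $BC$ and $B^TC$ are both polytopes. They have positive dimension,
because $B\ne0$ and $C$ has interior. Choose an edge of $B^TC$ with endpoints
$B^Tx^0,B^Tx^1$, and put $e=x^1-x^0$. Since $B^Te\ne0$, the function
$z\mapsto e\cdot z$ is nonconstant on $BC$, and hence on one of its edges. Label
the endpoints of that edge $By^0,By^1$ so that $\beta=e^TB(y^1-y^0)>0$.

Give each vertex $u$ two variables $x_u,y_u$. Edges of polytopes are exposed
faces, so a linear objective restricts $B^Tx_u$ and $By_u$ to the chosen edges.
Let $t_u,t'_u\in[0,1]$ be their positions along these edges. Then
\[
 \Phi=-\sum_{uv\in\Gamma}(x_u-x_v)^TB(y_u-y_v)
     =-\beta\sum_{uv\in\Gamma}(t_u-t_v)(t'_u-t'_v).
\]
The last sum is at most the mean of $\sum(t_u-t_v)^2$ and $\sum(t'_u-t'_v)^2$.
By convexity each of these is at most $\operatorname{mc}(\Gamma)$. Equality
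holds when $t=t'$ is the indicator of a maximum cut, so
$\min\Phi=-\beta\operatorname{mc}(\Gamma)$.

\subsection{Curved bodies}

Otherwise we may assume that $BC$ is not a polytope, since replacing $B$ by
$B^T$ does not change the family of problems. Let
$\varphi(z)=\max_{y\in C}z^TBy$ be its support function. This function is convex
and semialgebraic, and it is three times continuously differentiable on a dense
open set with finitely many components.

Suppose its Hessian vanished on that set. Then $\nabla\varphi$ would take
finitely many values there, all in $BC$, and $\varphi(z)=z\cdot\nabla\varphi(z)$
by homogeneity. By continuity $\varphi$ would be the support function of a
finite set, and $BC$ would be a polytope. Hence there is a rational point $z_0$
of the open set at which the Hessian $K$ is nonzero. It is positive semidefinite
and has entries in $\K$.

Let $r$ stand for $x_u$ or $x_u-x_v$, and let $y\in C$ be a fresh variable. For
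small $\theta>0$, Taylor's theorem gives, uniformly in $r$,
\[
 \min_{y\in C}\bigl[-\theta^{-2}(z_0+\theta r)^TBy\bigr]
 =-\theta^{-2}\varphi(z_0)-\theta^{-1}\nabla\varphi(z_0)\cdot r
  -\tfrac12r^TKr+O(\theta).
\]
The bracket has the form allowed in~\eqref{eq:bilinear}, and the affine part of
the right side can be cancelled. We may therefore add any number of terms
$-\alpha r^TKr$ with $\alpha\ge0$, using one fresh variable for each and an
inverse-polynomial $\theta$.

Put $\xi=K^{1/2}x$. It ranges over the set $C'=K^{1/2}C$, which has more than
one point. Call a function \emph{allowed} if it is an affine function plus a
nonnegative combination of terms $-|\xi_u|^2$ and $-|\xi_u-\xi_v|^2$, with
coefficients in $\K$. Translation preserves this class, so assume that the
smallest ball containing $C'$ is centred at the origin. Its boundary sphere
$\Sigma$ meets $C'$ in at least two points. Otherwise a small move of the centre
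towards the only contact point would reduce the radius.

Call $Q\subseteq C'\cap\Sigma$ \emph{selectable} if there is a finite list of
allowed functions, on a fixed block of variables, whose last set of successive
minima projects onto $Q$ in the first variable. The function $-|\xi|^2$ selects
$C'\cap\Sigma$.

\begin{lemma}
Some set of exactly two points is selectable.
\end{lemma}
\begin{proof}
Among the selectable sets with at least two points, choose $Q$ with the smallest
$\dim\aff Q$. Suppose it has three distinct points. Let $c$ be the point of
$\aff Q$ nearest the origin. Some two distinct points $\xi^0,\xi^1\in Q$ have a
midpoint $\mu\ne c$, and they can be chosen with coordinates in $\K$.

Take two copies of the block selecting $Q$, with first variables $\xi,\xi'$, and
apply each of its functions to both copies. On $\Sigma\times\Sigma$ the function
$|\xi+\xi'-2\mu|^2$ equals $-|\xi-\xi'|^2$ plus an affine function, so it agrees
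there with an allowed function. Append that function to the list. Its minimum is
zero, and the new list selects
\[
 Q'=\{\xi\in Q:2\mu-\xi\in Q\}\supseteq\{\xi^0,\xi^1\}.
\]
Each $\xi\in Q'$ satisfies $|\xi|=|2\mu-\xi|$, that is, $\xi\cdot\mu=|\mu|^2$.
On the other hand, $\mu-c$ is nonzero and orthogonal to $c$, so
$c\cdot\mu=|c|^2<|\mu|^2$. Thus $c\in\aff Q$ lies outside $\aff Q'$, and
$\dim\aff Q'<\dim\aff Q$. This contradicts the choice of $Q$.
\end{proof}

Give each vertex $u$ a block selecting two points $\xi^0,\xi^1$, with first
variable $\xi_u$. The coupling $\Phi=-\sum_{uv\in\Gamma}|\xi_u-\xi_v|^2$ has
minimum $-|\xi^0-\xi^1|^2\operatorname{mc}(\Gamma)$ over the restricted blocks.
The weights in Lemma~\ref{lem:penalty} are positive, so the penalized function
is allowed and can be simulated as above. This proves
Proposition~\ref{prop:bilinear}.\qed

\end{document}
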